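\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remintro}{Remark}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trd}{trdeg}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\SO}{SO}
\newcommand{\RC}{\mathcal R}
\newcommand{\MC}{\mathcal M}
\newcommand{\IC}{\mathcal I}
\newcommand{\EC}{\mathcal E}
\newcommand{\oG}{\mathfrak o}

\title{The $u$-invariant of function fields over complete local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
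\maketitle

\begin{abstract}
Let $K$ be a complete discretely valued field whose residue field $k$ has characteristic different from $2$. We show that the largest dimension of an anisotropic quadratic form over a function field in $d$ variables over $K$ is twice the corresponding number for $k$. This extends to every $d$ the theorem of Harbater, Hartmann and Krashen on curves. The method also applies over complete local domains of any dimension.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $k$ be a field of characteristic different from $2$. Its $u$-invariant $u(k)\in\mathbb N\cup\{\infty\}$ is the supremum of the dimensions of the anisotropic quadratic forms over $k$. Put
\[u_d(k)=\sup\{u(L): L/k \text{ finitely generated of transcendence degree } d\}.\]
Suppose that $k$ is the residue field of a complete discretely valued field $K$. The problem studied here is to compute $u_d(K)$ from $k$.

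Springer's theorem gives $u_0(K)=2u_0(k)$. The case of curves is much deeper. Parimala and Suresh \cite{PS} proved $u_1(\mathbb Q_p)=8$ for odd $p$, and Harbater, Hartmann and Krashen \cite{HHK1} obtained $u_1(K)=2u_1(k)$ for every $k$ by patching over fields. Their theorem was extended to other valuations by Mehmeti \cite{Meh} and by Becher, Daans and Mehmeti \cite{BDM}. These works rest on a local-global principle that is specific to curves. For $d\ge2$, the value of $u_d(K)$ has been found for special residue fields, by solving systems of quadratic forms. This is how Lang \cite{Lang} treats an algebraically closed residue field, and how Leep \cite{Leep}, using a theorem of Heath-Brown \cite{HB}, treats a finite one. Our main result answers the question in general.

\begin{theointro}\label{A}
Let $K$ be a complete discretely valued field whose residue field $k$ has characteristic different from $2$. Then $u_d(K)=2u_d(k)$ for every $d\geq0$.
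\end{theointro}

\begin{remintro}
\begin{enumerate}
\item In particular, $u_d(K)$ is finite as soon as $u_d(k)$ is. Nothing is assumed about systems of forms over $k$, or about the degrees of isotropic vectors.
\item For $k$ finite of odd order we recover Leep's equality $u_d(K)=2^{d+2}$, without using \cite{HB}.
\end{enumerate}
\end{remintro}

The base can be replaced by a complete local ring of any dimension.

\begin{theointro}\label{B}
Let $R$ be a complete noetherian local domain of positive dimension. Suppose that its residue field $k$ has characteristic different from $2$ and that $u_0(k)\ge2$. Let $F$ be a finitely generated extension of $\Frac R$, and write $\dim R+\trd(F/\Frac R)=d+1$. Then
\[u(F)\le 2u_d(k).\]
If $R$ is regular, then $u_e(\Frac R)=2u_{\dim R+e-1}(k)$ for every $e\ge0$.
\end{theointro}

\begin{remintro}
\begin{enumerate}
\item The condition $u_0(k)\ge2$ means that $k$ has a finite extension of even degree.
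\item Fraction fields of two-dimensional rings were treated in \cite{Hu,HHK2}. For Laurent series we get $u_0(k((t_1,\dots,t_m)))=2u_{m-1}(k)$. We compare this with a conjecture of Hu in Section \ref{comments}.
\end{enumerate}
\end{remintro}

Here are the main steps of the proof. Let $q$ be a form of dimension $2u_d(k)+1$ over $F$. We first find an analytic isotropic vector on any affinoid on which $q$ is unimodular. At a general point we only know that the Witt index is at least one. By induction, however, it is greater than $h$ along subvarieties of codimension $h$. This is enough for a Runge theorem, and Cartan's lemma then glues the local solutions. The condition on codimensions imitates the one of Eisenbud and Evans \cite{EE}.

The difficulty is to pass from an analytic solution to a rational one. By the theorem of Tsen and Lang, $q$ has large Witt index after a finite extension of the constants. We choose coordinates in which this extension splits near infinity. The connectivity of the Tits building then provides many mutually orthogonal isotropic vectors outside a large affinoid. Combining them with the analytic solution gives a rational vector which is almost isotropic and at which the linearized equation is solvable in bounded degree. Newton's method, in the form due to Tougeron \cite{To}, makes it isotropic. When $\dim R=1$ the Witt index is too small for this. We then treat one variable separately, by a variant of the patching of Harbater and Hartmann \cite{HH}.

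\subsection*{Notation and conventions}

In all rings $2$ is invertible. A \emph{quadratic space} is a projective module $V$ of constant finite rank with a quadratic form $q$ whose polar form $b(x,y)=q(x+y)-q(x)-q(y)$ is perfect. We write $Q_V$ for the smooth scheme of unimodular isotropic vectors. Any such vector belongs to a hyperbolic pair.

We use the following classical facts \cite{Lam,BDM}. Extensions of odd degree do not change the Witt index. A henselian valued field with value group $\Gamma$ and residue field $\kappa$ of characteristic different from $2$ has $u$-invariant $[\Gamma:2\Gamma]u(\kappa)$. A field with a discrete valuation of residue field $\kappa$ has $u$-invariant at least $2u(\kappa)$. Hence
\begin{equation}\label{double}
u_{j+1}(k)\ge2u_j(k).
\end{equation}
Finally $u_e(\Omega)=2^e$ if $\Omega$ is algebraically closed.

A \emph{Tate ring} is always complete, with a noetherian ring of definition. We refer to \cite[\S2]{Hub} and \cite[\S2.4]{KL} for the following properties. Rational localizations are flat, and are Tate rings in this sense. Tate's acyclicity theorem and the open mapping theorem hold, and submodules of finite modules are closed. A \emph{point} $x$ is a continuous valuation of rank one, and $\mathcal H(x)$ is its completed residue field. Every maximal ideal is the support of a point. An element $f$ is topologically nilpotent if $|f(x)|<1$ at all points.

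\section{Isotropic vectors over Tate rings}

\subsection{Definitions and general position}

\begin{defi}
A quadratic space $V$ over a Tate ring $A$ satisfies (W) if, for every rational localization $B$ of $A$ and every point $x$ of $B$ with support $\mathfrak p$, the Witt index of $V\otimes\mathcal H(x)$ is greater than $\hgt\mathfrak p$.
\end{defi}

If $V$ satisfies (W) and has odd rank $n$, then $n\ge2\dim B+3$ for every such $B\neq0$.

\begin{lem}\label{general}
Let $V$ be a quadratic space of rank at least $3$ over a Tate ring $B$ of finite dimension. Let $\Sigma\subset Q_V$ be a closed subset which has codimension greater than $\dim B$ in every fibre. Then the elements of $Q_V(B)$ which avoid $\Sigma$ are dense.
\end{lem}

\begin{proof}
Let $v\in Q_V(B)$. Choose a linear surjection $t\mapsto X_t$ from $B^s$ onto $\mathfrak{so}(V)$. On the open set of $\mathbb A^s_B$ where $1-X_t$ is invertible, the map $t\mapsto(1+X_t)(1-X_t)^{-1}v$ to $Q_V$ is flat. So the inverse image $\Sigma'$ of $\Sigma$ has dimension less than $s$.

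Let $\varpi$ be a topologically nilpotent unit. The hyperplanes $t_1=\varpi^j$ are pairwise disjoint, so almost all of them contain no irreducible component of $\Sigma'$. Cut by one of these, and continue with $t_2,\dots,t_s$. The dimension drops at each step. We obtain arbitrarily small $t\in B^s$ which avoid $\Sigma'$.
\end{proof}

\subsection{Approximation and gluing}

\begin{theo}\label{oka}
Let $V$ be a quadratic space of odd rank $n$ over a Tate ring $A$, satisfying \textup{(W)}.
\begin{enumerate}
\item $Q_V(A)$ is nonempty.
\item If $A\to B$ is a rational localization with dense image, $Q_V(A)$ has dense image in $Q_V(B)$.
\end{enumerate}
\end{theo}

\begin{proof}
We use induction on $n$. If $n=1$, then $A=0$ and there is nothing to prove.

We first prove (2) under the assumption $Q_V(A)\ne\emptyset$. Write
\[V=A^2\perp V',\qquad q(x,y,z)=xy+q(z).\]
Let $(x,y,z)\in Q_V(B)$. The locus $x=0$, $z=0$ has codimension $n-2>\dim B$ in $Q_V$. By Lemma \ref{general} we may therefore assume that $sx+b(z,c)=1$ for some $s\in B$, $c\in V'_B$.

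Choose $x'\in A$ close to $x$. After adding a high power of a topologically nilpotent unit, $x'$ lies in no associated prime of $A$. We have
\[q(x',y+ts,z+tc)=(x'-x)y+\bigl(1+s(x'-x)\bigr)t+q(c)t^2,\]
and this polynomial has a small root $t\in B$. So we may assume that $x$ comes from a nonzerodivisor of $A$ and that $(x,z)$ is still unimodular.

By flatness, $x$ is a nonzerodivisor in every rational localization of $A$. The rational localizations of $A/x$ are the reductions of those of $A$. Passing from $(A,V)$ to $(A/x,V'/x)$ lowers Witt indices by one and heights by at least one, so $V'/x$ satisfies (W). The class of $z$ lies in $Q_{V'}(B/x)$. By induction it is a limit of elements $\bar z_i\in Q_{V'}(A/x)$.

Since $xV'$ is dense in $xV'_B$, we can lift the $\bar z_i$ to elements $z_i\in V'$ which tend to $z$. Put $y_i=-q(z_i)/x\in A$. Then $(x,y_i,z_i)\in Q_V(A)$. Multiplication by $x$ is a homeomorphism of $B$ onto $xB$, so $y_i\to y$. This proves the density.

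Now we prove (1). The statement holds locally on the adic spectrum. Indeed, by approximating a hyperbolic pair over a completed residue field, we find on a rational neighbourhood vectors $a,c$ with $b(a,c)=1$ and $q(a)q(c)$ topologically nilpotent. The equation $q(a+tc)=0$ then has a solution with $b(a+tc,c)$ invertible.

By Tate's reduction to Laurent coverings \cite[Lemma 2.4.19]{KL}, it remains to treat a covering given by $A_-=A\langle f\rangle$ and $A_+=A\langle f^{-1}\rangle$, assuming that $Q_V(A_\pm)\ne\emptyset$. Let $A_0$ be the ring of the intersection, and fix $v_-\in Q_V(A_-)$. The image of $A_+$ is dense in $A_0$. By the first part, there is $v_+\in Q_V(A_+)$ as close to $v_-$ over $A_0$ as we wish. Complete $v_-$ to a hyperbolic pair $(v_-,v^*)$. The product of the reflections in $v_+-v^*$ and $v_--v^*$ is an element $g\in\SO(V)(A_0)$, close to $1$, with $gv_-=v_+$.

We conclude with Cartan's argument. Write $c(X)=(1+X)(1-X)^{-1}$ and $g=c(X)$. By acyclicity and the open mapping theorem, $X=X_--X_+$ with $X_\pm\in\mathfrak{so}(V_{A_\pm})$ of norm $O(\|X\|)$. Then $c(X_+)\,g\,c(X_-)^{-1}=c(X')$ with $\|X'\|=O(\|X\|^2)$. Iteration gives $g_\pm\in\SO(V)(A_\pm)$ with $g_+g=g_-$. The vectors $g_+v_+$ and $g_-v_-$ glue to an element of $Q_V(A)$.
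\end{proof}

\section{Statements and strategy}\label{strategy}

\subsection{The induction}

The lower bounds in Theorems \ref{A} and \ref{B} are easy. If $R$ is regular of dimension $m$, the order valuation of $\Frac R$ is discrete, with residue field $k(x_1,\dots,x_{m-1})$. A function field $L/k$ in $m+e-1$ variables is a function field in $e$ variables over this residue field. Take a Gauss extension and lift minimal polynomials. This makes $L$ the residue field of a discrete valuation on a function field in $e$ variables over $\Frac R$.

For the upper bounds we suppose $u_0(k)\ge2$ until \S\ref{odd}, and we argue by induction on $d$, for all $R$ with residue field $k$ at once. We may assume that $u_d(k)$ is finite. Fix $R$ and $F$ as in Theorem \ref{B}, and a nondegenerate form $q$ on $F^n$, where
\[n=2u_d(k)+1\ge2^{d+2}+1.\]
We must show that $q$ is isotropic.

Let $\mathfrak q$ be a prime of $R$, and $L$ an extension of $\kappa(\mathfrak q)$. Put $\delta(L)=\dim R/\mathfrak q+\trd(L/\kappa(\mathfrak q))$. The induction hypothesis and \eqref{double} give
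\begin{equation}\label{ind}
u(L)\le u_{\delta(L)}(k)\qquad\text{if }\delta(L)\le d.
\end{equation}
Here $L$ need not be finitely generated, since each form is defined over a finitely generated subextension.

\begin{prop}\label{analytic}
Let $S\subset F$ be an $R$-subalgebra essentially of finite type, let $0\ne\varpi\in S$, and let $\widehat S$ be the $\varpi$-adic completion. Suppose that $q$ makes $S[1/\varpi]^n$ a quadratic space $V$. Then $B=\widehat S[1/\varpi]$ has dimension at most $d$, and $Q_V(B)\ne\emptyset$.
\end{prop}

\begin{proof}
We check (W). A rational localization of $B$ has the same form as $B$, with $S$ replaced by a ring $S[f_1/g,\dots,f_s/g]$. So it suffices to consider a point $x$ of $B$. Let $h$ be the height of its support, $\lambda\ge1$ its rational rank and $L$ its residue field. Let $\mathfrak c\ni\varpi$ be its centre on $S$, and $\mathfrak q=\mathfrak c\cap R$.

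The local rings of $S$ and $\widehat S$ at $\mathfrak c$ have the same dimension and residue field. Abhyankar's inequality, applied modulo the support of $x$, gives
\[\lambda+\trd(L/\kappa(\mathfrak c))\le\hgt\mathfrak c-h.\]
The dimension inequality \cite[Theorem 15.5]{Mat} gives $\hgt\mathfrak c+\delta(\kappa(\mathfrak c))\le d+1$. Thus $\delta(L)\le d+1-h-\lambda$, and in particular $h\le d$. By \eqref{ind} and \eqref{double},
\[u(\mathcal H(x))\le2^\lambda u_{d+1-h-\lambda}(k)\le2u_{d-h}(k).\]
So the Witt index at $x$ is greater than $u_d(k)-u_{d-h}(k)\ge2^h-1\ge h$. Now apply Theorem \ref{oka}.
\end{proof}

This settles the case where $F$ is finite over $\Frac R$: take for $S$ the normalization of $R$ in $F$, which is already complete for any $\varpi$ in the maximal ideal of $R$.

\subsection{Approximate solutions}\label{setting}

Let $E\subset F$ be a subfield containing $R$, such that $F/E$ is a regular extension of transcendence degree $e$ with
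\[1\le e\le d-1.\]
Put
\[\rho=2^{e+1}-1,\qquad w=\rho+2d+e.\]
Since $n$ is odd, the Witt index of $q$ over $F\otimes_E\overline E$ is at least $2^{d+1}-2^{e-1}+1$. This number is at least $w$. Indeed, the difference increases with $d$, and it equals $3(2^{e-1}-e)\ge0$ for $d=e+1$. Purely inseparable extensions have odd degree. Hence there is a finite Galois extension $E_1/E$, with group $G$, such that $q$ has Witt index at least $w$ over $F_1=F\otimes_EE_1$.

Let $\Lambda\subset E$ be a local $R$-subalgebra essentially of finite type, which is not a field, and such that $E$ is finite over $\Frac\Lambda$. Let $\mathfrak m$ be its maximal ideal and $\Lambda'$ its normalization in $E$. Write $E_1=E(\theta)$ with $\theta$ integral over $\Lambda'$. For a $\Lambda'$-module $P$ we put $P[\theta]=P\otimes_{\Lambda'}\Lambda'[\theta]$, a finite direct sum of copies of $P$. All these rings are excellent, so the normalizations that occur are finite.

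The following statement is proved in Sections \ref{charts} and \ref{global}.

\begin{prop}\label{key}
There are a vector $v\in F^n$, finite $\Lambda'$-submodules $\Gamma\subset F^n$ and $0\ne W\subset F$, an element $\pi\in\mathfrak m$ and a totally isotropic subspace $J\subset F_1^n$ such that
\begin{enumerate}
\item $q(v)\in W$, $\ b(v,\Gamma)\subset W$ and $b(\Gamma,\Gamma)\subset\pi W$;
\item $b(v,\Gamma[\theta]\cap J)=W[\theta]$.
\end{enumerate}
\end{prop}

\begin{coro}\label{newton}
Let $\widehat\Lambda$ be the $\mathfrak m$-adic completion. There is $\gamma_0\in\Gamma\otimes_\Lambda\widehat\Lambda$ such that $q(v+\gamma_0)=0$ in $W\otimes_\Lambda\widehat\Lambda$ and $b(v+\gamma_0,\cdot)$ maps $(\Gamma[\theta]\cap J)\otimes_\Lambda\widehat\Lambda$ onto $W[\theta]\otimes_\Lambda\widehat\Lambda$.
\end{coro}

\begin{proof}
Taking the coefficient of $\theta^0$ in (2) gives $b(v,\Gamma)=W$. If $\gamma\in\Gamma$ and $q(v+\gamma)\in\pi^iW$, choose $\varepsilon\in\pi^i\Gamma$ with $b(v,\varepsilon)=-q(v+\gamma)$. Then
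\[q(v+\gamma+\varepsilon)=b(\gamma,\varepsilon)+q(\varepsilon)\in\pi^{i+1}W.\]
Starting from $\gamma=0$, we obtain $\gamma_0$ in the limit. The maps $b(v+\gamma_0,\cdot)$ and $b(v,\cdot)$ agree modulo $\pi$, so Nakayama's lemma gives the surjectivity.
\end{proof}

This finishes the induction step when $\dim R\ge2$ and $F$ is not finite over $\Frac R$. After a finite purely inseparable extension of $F$, we may assume that $F$ is regular over a finite extension $E$ of $\Frac R$. Take $\Lambda=R$. Then $v+\gamma_0$ is an isotropic vector in $F^n$, and it is nonzero because $W\neq0$. The case $\dim R=1$ is treated in Section \ref{dvr}.

\section{Geometry of the charts at infinity}\label{charts}

We keep the notation of \S\ref{setting}.

\subsection{A family of homogeneous polynomials}

The number $\rho$ comes from the following lemma, which is a weak form of what Fr\"oberg's conjecture \cite{Fr} predicts.

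\begin{lem}\label{forms}
Fix an infinite field and integers $e,c\ge0$. For all large $M$ there are $2^{e+1}-1$ forms of degree $M$ in $X_0,\dots,X_e$ whose ideal contains all forms of degree $2M-c$. The first can be taken to be $X_0^M$, and the others to lie in $(X_1,\dots,X_e)$.
\end{lem}

\begin{proof}
The case $e=0$ is clear. Let $e\geq1$. For $0\le i\le M/2$, choose by induction a vector $\psi_i$ of $2^e-1$ forms of degree $M-i$ in $X_1,\dots,X_e$, whose ideal contains all forms of degree at least $2(M-i)-c-1$ in these variables. We take $X_0^M$ and the entries of the two vectors
\[P^\epsilon=\sum_{i\equiv\epsilon\ (2)}\tau^{i^2}X_0^i\psi_i\qquad(\epsilon\in\mathbb Z/2),\]
for a scalar $\tau\ne0$ to be chosen.

Consider multipliers $h^\epsilon=\sum_j\tau^{j^2}X_0^jh_j^\epsilon$, where $h_j^\epsilon$ is a vector of forms of degree $M-c-j$ in $X_1,\dots,X_e$. For $0\le l<M$, divide the coefficient of $X_0^l$ in $P^0\cdot h^0+P^1\cdot h^1$ by $\tau^{\lceil l^2/2\rceil}$. This defines a linear map of the $h_j^\epsilon$, polynomial in $\tau$, and we need it to be surjective. At $\tau=0$ its components are
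\[\psi_i\cdot h_i^{i}\quad(l=2i),\qquad\psi_i\cdot h_{i+1}^{i}+\psi_{i+1}\cdot h_i^{i-1}\quad(l=2i+1).\]
The first can be prescribed by choosing $h_i^i$. The second can be prescribed by choosing the $h_{i+1}^i$ successively. So the map is surjective at $\tau=0$, hence for almost all $\tau$.
\end{proof}

Apply the lemma over $\Frac\Lambda$ with $c=e+1$, and clear denominators. We get forms $\Psi_1=X_0^{M_0}$ and $\Psi_2,\dots,\Psi_\rho\in(X_1,\dots,X_e)$ of degree $M_0$ over $\Lambda$, and a nonzero $\pi\in\mathfrak m$, with
\begin{equation}\label{psi}
\pi\,(X_0,\dots,X_e)^{2M_0-e-1}\subset(\Psi_1,\dots,\Psi_\rho).
\end{equation}
Let $h\in\Lambda'[X]$ be the minimal polynomial of $\theta$, and $\beta$ its discriminant. We also require that $\beta$ divide $\pi$ in $\Lambda'$. Then $C[\theta]$ is an \'etale $G$-Galois extension of $C=\Lambda'[1/\pi]$.

\subsection{A map to the Tits building}

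Let $\mathcal P$ be the complex of flags of totally isotropic subspaces $I\subset F_1^n$ with
\begin{equation}\label{dims}
\rho+d+1\le\dim I\le\rho+d+e=w-d.
\end{equation}
It is obtained by selecting $e$ types of vertices in a spherical building. Buildings and their type-selected subcomplexes are shellable \cite{Bj}, so $\mathcal P$ is $(e-2)$-connected.

Let $\Delta=G*\dots*G$ be the join of $e$ copies of $G$, with points written $\sum_js_j\sigma_j$. It is a finite free $G$-complex of dimension $e-1$. Extending over one orbit of cells at a time, we get a continuous $G$-map
\[f:\Delta\longrightarrow|\mathcal P|.\]
Its image lies in a finite $G$-stable subcomplex. Let $\IC$ be the set of vertices of this subcomplex, and $f_I$ ($I\in\IC$) the barycentric coordinates of $f$.

Choose an $F$-linear map $\ell=(\ell_1,\dots,\ell_\rho):F^n\to F^\rho$ which is surjective on each $I\in\IC$ after extension of scalars. Choose a totally isotropic $J\subset F_1^n$ of dimension $w$ with $I\cap J^\perp=0$ for each $I\in\IC$. Both conditions are open and nonempty. They can be met because rational points are dense in affine space and in $\SO(q)$.

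Let $t_1,\dots,t_e$ be a transcendence basis of $F/E$, and put $T_j=\beta^2/h(t_j)$. Choose a nonzero $\varpi\in\pi\Lambda[T_1,\dots,T_e]$, and let $A$ be the normalization of $\Lambda[T,\varpi^{-1}]$ in $F$. We take $\varpi$ so divisible that the following hold: $V=(A^n,q)$ is a quadratic space; $\ell$ is defined over $A$; the spaces $I$ and $J$ come from free direct summands of $V[\theta]$, denoted by the same letters; and the conditions on $\ell$ and $J$ hold in every fibre.

\subsection{The charts}

Let $r$ be a large integer. Put
\[\MC=\{T^\alpha\varpi^a:(\alpha,a)\in\mathbb N^e\times\mathbb Z,\ \|(\alpha,a)\|\le r\},\qquad y_0=\varpi^{-2r},\]
where the norm is euclidean and monomials are indexed by their exponents. Let $\RC=\bigoplus_{M\ge0}\RC_Mz^M$ be the normalization of $\Lambda[yz:y\in\MC\cup\{y_0\}]$ in $F(z)$. The $\RC_M$ are finite $\Lambda'$-submodules of $F$. They increase with $M$, and their union is $A$. Fix $c\geq1$ such that $\RC_c$ contains $1/\pi$ and the coefficients of $q$.

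For $y,y'\in\MC\cup\{y_0\}$, put
\[S_y=\bigcup_My^{-M}\RC_M,\qquad S_{yy'}=S_y[y/y']=\bigcup_M(yy')^{-M}\RC_{2M}.\]
Complete these rings $y^{-1}$-adically and put $B_y=\widehat S_y[y]$, $B_{yy'}=\widehat S_{yy'}[y]$. These are Tate rings and $A$-algebras, and $B_{yy'}$ is a rational localization of both $B_y$ and $B_{y'}$. We say that $y$ \emph{meets} $y'$ if $B_{yy'}\ne0$.

At a point of $B_y$, the monomial $y$ has the largest absolute value among $\MC\cup\{y_0\}$, and this value exceeds $1$. So the vector $(\log^+|T_1|,\dots,\log^+|T_e|,\log|\varpi|)$ is nonzero. Rescale it to a unit vector $p=(\tau_1,\dots,\tau_e,\eta)$, the \emph{direction} of the point. Rounding $rp$ towards zero shows that, on this scale,
\[r-\sqrt{e+1}\le\max_{y\in\MC}\log|y|\le r.\]
We deduce the following facts, where $o(1)$ refers to $r\to\infty$ and is uniform.
\begin{itemize}
\item On $B_{y_0}$ we have $\eta\le-\frac12+o(1)$.
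\item On $B_y$, for $y=T^\alpha\varpi^a\in\MC$, we have $\eta\ge-\frac12$ and $\langle(\alpha,a),p\rangle\ge r-\sqrt{e+1}$. Hence $p=(\alpha,a)/r+o(1)$.
\item On these last charts $\sum_j\tau_j$ has a positive lower bound independent of $r$. Indeed $-\frac12\le\eta\le\deg(\varpi)\max_j\tau_j$ and $\|p\|=1$.
\end{itemize}
Call $y$ \emph{inner} if $\eta<-\frac1{10}$ at all points of $B_y$. For large $r$, the chart $y_0$ is inner, and so is every chart which meets a chart meeting $y_0$.

\begin{lem}\label{labels}
Let $r$ be large. For each $y\in\MC$ there are locally constant maps $I_y,I_y^+:\Spec B_y[\theta]\to\IC$, with $I_y$ equivariant under $G$, such that $I_{y'}\subset I_y^+$ on $\Spec B_{yy'}[\theta]$ for all $y,y'\in\MC$.
\end{lem}

\begin{proof}
Assume $B_y\ne0$, and let $Z(y)$ be the set of $j$ such that $\tau_j>0$ at all points of $B_y$. For $j\in Z(y)$, the element $T_j$ is invertible in $B_y$ and $T_j^{-1}$ is topologically nilpotent. The element $t_j$ is integral over $\Lambda'[T_j^{-1}]$, so it lies in $A[T_j^{-1}]$ and is power-bounded in $B_y$. Write $\beta=a_0h+a_1h'$ in $\Lambda'[X]$. Then
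\[\beta^{-2}h\bigl(t_j+\beta a_1(t_j)s\bigr)\in T_j^{-1}+\bigl(1-\beta a_0(t_j)T_j^{-1}\bigr)s+s^2\Lambda'[t_j,s].\]
This polynomial has a root $s$ given by a power series in $T_j^{-1}$ with coefficients in $\Lambda'[t_j]$, independent of $y$. We get a root of $h$ in $B_y$. It trivializes the $G$-torsor $\Spec B_y[\theta]$, and so defines a locally constant equivariant map $\sigma_j:\Spec B_y[\theta]\to G$. These maps agree on overlaps.

Choose a point of $B_y$, and let $(s_j)_{j\in Z(y)}$ be proportional to $(\tau_j)_{j\in Z(y)}$ there, with sum $1$. For large $r$ this makes sense, since $\tau_j=o(1)$ for $j\notin Z(y)$. We obtain a locally constant equivariant map
\[\phi_y=\sum_{j\in Z(y)}s_j\sigma_j:\Spec B_y[\theta]\longrightarrow\Delta.\]
On an overlap, $\phi_y$ and $\phi_{y'}$ are at distance $o(1)$.

Since $G$ acts freely on $\Delta$, we can choose $I_y$ equivariantly, as a function of $\phi_y$, with $f_{I_y}(\phi_y)\ge1/e$. Let $I_y^+$ be the largest member of the flag $\{I:f_I(\phi_y)>0\}$. By uniform continuity of $f$, we have $f_{I_{y'}}(\phi_y)>0$ on overlaps once $r$ is large. This gives the inclusion.
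\end{proof}

From now on $r$ is fixed.

\subsection{Orthogonal families of local vectors}

Let $\mathcal N=\{(y_0,1)\}\cup(\MC\times\{1,\dots,\rho\})$.

\begin{prop}\label{local}
There are vectors $v_{y,i}\in B_y^n$ and $v^*_{y,i}\in J\otimes_AB_y$, for $(y,i)\in\mathcal N$, which satisfy the following on each $B_{yy'}[\theta]$.
\begin{enumerate}
\item[(a)] $b(v_{y',i'},v_{y,i})=0$.
\item[(b)] $b(v_{y',i'},v^*_{y,i})=\delta_{ii'}$ if $y\in\MC$, or if $y=y'=y_0$.
\item[(c)] $b(v_{y',i'},v^*_{y_0,1})\in\pi^2\widehat S_{y_0y'}[\theta]$ if $y'\in\MC$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $S$ be the normalization of $\Lambda[\varpi,\varpi^{10}T_1,\dots,\varpi^{10}T_e]$ in $F$, and let $B=\widehat S[1/\varpi]$, with the $\varpi$-adic completion. We have $S[1/\varpi]=A$. On an inner chart, $\varpi$ and the $\varpi^{10}T_j$ are topologically nilpotent. So $A\to B_y$ extends continuously to $B$, compatibly on overlaps. By Proposition \ref{analytic}, $\dim B\le d$ and there is $v_0\in Q_V(B)$.

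For $I\in\IC$, consider the following closed subsets of $Q_V$ over $A[\theta]$:
\[\Sigma_I=\{x:x\perp I\cap\ker\ell\},\qquad
\Sigma_I'=\{x:x+\iota\in J^\perp\text{ for some }\iota\in I\cap x^\perp\}.\]
In each fibre $\Sigma_I$ has codimension $\dim I-\rho$. The set $\Sigma'_I$ consists of the nonzero vectors $x'-\iota\in J^\perp\oplus I$ with $q(x')=b(x',\iota)=0$. The first equation is nontrivial, since $n>2w$. The second is an irreducible quadric which does not divide the first. So $\Sigma_I'$ has codimension $w-\dim I+1$. By \eqref{dims}, both codimensions exceed $d$. Apply Lemma \ref{general} to the images of these sets under the finite map which forgets $\theta$. We may then assume that $v_0$ avoids all of them.

Let $y\in\MC$. The equivariant family $I_y$ descends to a totally isotropic direct summand $N_y$ of $B_y^n$, and $\ell:N_y\to B_y^\rho$ is surjective. If $y$ is inner, then $(\ell,b(v_0,\cdot)):N_y\to B_y^{\rho+1}$ is surjective as well, because $v_0$ avoids the $\Sigma_I$. Choose $v_{y,i}\in N_y$ with $\ell_{i'}(v_{y,i})=\delta_{ii'}$, and orthogonal to $v_0$ if $y$ is inner. Put $v_{y_0,1}=v_0$. Then (a) follows from Lemma \ref{labels}.

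Since $v_0$ avoids the $\Sigma_I'$, it is nowhere orthogonal to $J$. So there is $v^*_{y_0,1}\in J\otimes_AB_{y_0}$ with $b(v_0,v^*_{y_0,1})=1$. Multiply $v_0$ by $\varpi^{-j}$ and $v^*_{y_0,1}$ by $\varpi^j$. For large $j$ this gives (c), and it preserves the other conditions.

It remains to choose $v^*_{y,i}$ for $y\in\MC$. If $y$ does not meet $y_0$, we use $I_y^+\cap J^\perp=0$ and take $v^*_{y,i}$ such that $b(\cdot,v^*_{y,i})=\ell_i$ on $I_y^+$. Suppose that $y$ meets $y_0$. Since $v_0$ avoids the $\Sigma_I$ and the $\Sigma'_I$, the module
\[(I_y^+\cap v_0^\perp)\oplus B_y[\theta]\,v_0\]
is a direct summand which meets $J^\perp$ trivially in every fibre. So every linear form on it comes from $J$. Take $v^*_{y,i}$ which induces $\ell_i$ on the first summand and has value $\delta_{i1}$ on $v_0$. Every $y'\in\MC$ which meets $y$ is inner, so $v_{y',i'}$ lies in the first summand on the overlap. This proves (b).
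\end{proof}

\section{From local vectors to a rational vector}\label{global}

We now prove Proposition \ref{key}. We identify $\RC_M$ with the part of degree $M$ of $\RC$, and give degree $1$ to the elements of $\MC\cup\{y_0\}$. Recall that $\RC_{M-c}\subset\pi\RC_M$.

\subsection{Truncation}

Choose $a\ge0$ such that the vectors $v_{y,i}$ and $v^*_{y,i}$ have coordinates in $y^a\widehat S_y[\theta]$. Put $m=2a+3c$.

\begin{lem}\label{truncate}
For some $N$ there are vectors $U_{y,i}\in\RC_{N+a}^n$ and $U^*_{y,i}\in\RC_{N+a}[\theta]^n\cap J$, for $(y,i)\in\mathcal N$, with
\[b(U_{y',i'},U_{y,i})\in\pi\RC_{2N-m},\qquad
b(U_{y',i'},U^*_{y,i})\in\epsilon\,(yy')^N+\pi^2\RC_{2N}[\theta].\]
Here $\epsilon=\delta_{ii'}$ in case \textup{(b)} of Proposition \ref{local}, and $\epsilon=0$ in case \textup{(c)}.
\end{lem}

\begin{proof}
The ring $S_y[y]$ has dense image in $B_y$. Approximate $v_{y,i}$ and $v^*_{y,i}$ by vectors with coordinates in $y^aS_y$ and $y^aS_y[\theta]$, the latter in $J$. The ideals $\pi y^{-m}S_{yy'}$ and $\pi^2S_{yy'}$ are open. So, for good enough approximations, (a) holds modulo the first ideal, and (b) and (c) hold modulo the second. Multiply the vectors of index $y$ by $y^N$, and use the descriptions of $S_y$ and $S_{yy'}$ as unions. Every large $N$ works.
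\end{proof}

\subsection{The linearized equation}

Let $\oG$ be the homogeneous ideal of $\RC$ generated by the $y\in\MC$, and $\oG_N$ the one generated by their $N$-th powers. The ring $\RC/\oG_N$ is finite over $\Lambda[y_0]$.

\begin{lem}
There are homogeneous $x_0,\dots,x_e\in\RC$ of the same degree $\nu>0$, with $x_1,\dots,x_e\in\oG$, such that $\RC$ is finite over $\Lambda[x_0,\dots,x_e]$.
\end{lem}

\begin{proof}
Regard $T_1,\dots,T_e,\varpi,z$ as independent variables. The monomials $yz$ then generate a domain of dimension $e+2$ over $\Lambda/\mathfrak m$, and $\overline\RC=\RC/\mathfrak m\RC$ is finite over this domain. As $z^c\in\pi\RC$, we get $\dim\overline\RC\le e+1$. Also $\dim\overline\RC/\oG\le1$. By homogeneous prime avoidance there are $x_1,\dots,x_e\in\oG$ which cut $\overline\RC$ down to dimension at most one, and then an $x_0$ which cuts it down to dimension zero. Replace them by powers of equal degree, and apply Nakayama's lemma in each degree.
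\end{proof}

Let $L$ be a large integer, and put
\[M=M_0L\nu,\qquad j=2M-m,\qquad\Phi_i=\Psi_i(x_0^L,\dots,x_e^L)\in\RC_M.\]
A monomial of degree at least $L(2M_0-1)$ in $x_0,\dots,x_e$ is divisible by a monomial of degree $2M_0-e-1$ in $x_0^L,\dots,x_e^L$. So \eqref{psi} gives a constant $c'$, independent of $L$, such that
\begin{equation}\label{phi}
\pi\RC_s\subset(\Phi_1,\dots,\Phi_\rho)\qquad\text{for }s\ge2M-L\nu+c'.
\end{equation}
For large $L$ we have $\Phi_1\in(y_0^N)+\oG_N$, and $\Phi_i\in\oG^L\subset\oG_N$ for $i\ge2$. We can therefore write
\[\Phi_i=\sum_{y:\,(y,i)\in\mathcal N}g_{y,i}\,y^N,\qquad g_{y,i}\in\RC_{M-N}.\]
Define
\[v=\sum_{(y,i)\in\mathcal N}g_{y,i}U_{y,i},\qquad W=\pi\RC_j,\qquad
\Gamma=\{\gamma\in\RC_{M-m+a}^n:b(v,\gamma)\in W\}.\]

\begin{proof}[Proof of Proposition \ref{key}]
Lemma \ref{truncate} gives $q(v)\in W$. Moreover
\[b(\Gamma,\Gamma)\subset\RC_{2M-2m+2a+c}=\RC_{j-2c}\subset\pi W.\]
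This proves (1). Modulo $\pi^2\RC_{M+N}[\theta]$, the same lemma gives
\begin{equation}\label{gens}
b(v,U^*_{y,i})\equiv y^N\Phi_i\quad(y\in\MC),\qquad b(v,U^*_{y_0,1})\equiv y_0^{2N}g_{y_0,1}.
\end{equation}
Let $\mathfrak b\subset\RC$ be the ideal generated by the right-hand sides, which have degree $M+N$. We claim that $\pi\RC_j\subset\mathfrak b$ for large $L$.

By \eqref{phi} with $s=j-N$, we have $\pi(\oG_N)_j\subset\mathfrak b$. Modulo $\oG_N$, the last generator of $\mathfrak b$ is $y_0^N\Phi_1=y_0^Nx_0^{M_0L}$. The ring $\RC/\oG_N$ is finite over both $\Lambda[y_0]$ and $\Lambda[x_0]$. So, from a degree independent of $L$ onwards, multiplication by $y_0$ or by $x_0$ maps one graded piece onto another. Hence $\RC_j\subset\mathfrak b+\oG_N$ for large $L$, and the claim follows.

Let $H$ be the $\Lambda'[\theta]$-module generated by the vectors $gU^*_{y,i}$ with $g\in\RC_{j-M-N}$. It lies in $\RC_{M-m+a}[\theta]^n\cap J$. By \eqref{gens} and the claim,
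\[b(v,H)\subset\RC_j[\theta],\qquad W[\theta]\subset b(v,H)+\pi W[\theta].\]
Nakayama's lemma, applied to the image of $W[\theta]$ in $\RC_j[\theta]/b(v,H)$, gives $W[\theta]\subset b(v,H)$. An element $\gamma\in H$ with $b(v,\gamma)\in W[\theta]$ belongs to $\Gamma[\theta]$. This proves (2).
\end{proof}

\section{The case of a discrete valuation ring}\label{dvr}

\subsection{Patching in the last variable}

We finish the induction step of Section \ref{strategy} when $\dim R=1$. Normalizing $R$ replaces $k$ by a finite extension $k'$. The arguments above still apply over the normalization, since it is finite over $R$. So we may work over the ring of integers $O$ of the complete discretely valued field $K=\Frac R$, with uniformizer $\pi_K$. The case $d=0$ has been treated. For $d=1$ we have $u_1(K)=2u_1(k')\le2u_1(k)$ by \cite[Theorem 4.10]{HHK1}, in the form given in \cite[Theorem 1.1]{BDM}. Let $d\ge2$.

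After a finite purely inseparable extension, $F$ is regular of transcendence degree $e=d-1$ over a function field $E$ in one variable over $K$. Choose $E_1$ as in \S\ref{setting}. Some place of $E/K$ splits completely in $E_1$. This is the usual consequence of the fact that the values of a nonconstant polynomial over $K[X]$ have infinitely many prime divisors. Choose $t\in E$ whose only pole is this place. Consider the fields
\[\EC_-=\Frac K\langle t\rangle,\qquad\EC_+=\Frac O[[t^{-1}]],\qquad\EC_0=O((t^{-1}))^\wedge[1/\pi_K],\]
where the completion is $\pi_K$-adic. The first two are subfields of the complete valued field $\EC_0$, and $\EC_+$ is dense. Weierstrass preparation gives $\EC_-\cap\EC_+=K(t)$, as in \cite{HH}.

The field $E_1$ embeds over $E$ in the henselization of $E$ at the pole of $t$, and algebraic power series have positive radius of convergence. After multiplying $t$ by a power of $\pi_K$, we therefore have an $E$-algebra map
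\begin{equation}\label{split}
E_1\longrightarrow E\otimes_{K(t)}\EC_+.
\end{equation}

Apply Proposition \ref{key} and Corollary \ref{newton} with $\Lambda=O[\pi_Kt]_{(\pi_K,\pi_Kt)}$. Its completion $O[[\pi_Kt]]$ lies in $O\langle t\rangle$. Write $\Gamma_*=\Gamma\otimes_\Lambda\EC_*$ and $W_*=W\otimes_\Lambda\EC_*$. The map $\varphi(\gamma)=q(v+\gamma)$ is a polynomial map of degree at most two between finite-dimensional $K(t)$-vector spaces. It has a zero $\gamma_0\in\Gamma_-$ at which its differential is surjective.

Transport $\Gamma[\theta]\cap J$ by \eqref{split}. By Corollary \ref{newton}, we find a decomposition $\Gamma_+=\Gamma'\oplus\Gamma''$ such that $q$ vanishes on $\Gamma'$ and $b(v+\gamma_0,\cdot):\Gamma'\otimes\EC_0\to W_0$ is bijective. Let $\mathrm{pr}$ be the projection to $\Gamma''$. We have
\[\varphi(\gamma'+\gamma'')=\varphi(\gamma'')+b(v+\gamma'',\gamma'),\]
which is affine in $\gamma'$. It follows that a zero $\gamma\in\Gamma_0$ of $\varphi$ near $\gamma_0$ belongs to $\Gamma_+$ as soon as $\mathrm{pr}(\gamma)\in\Gamma''$.

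Next we parametrize the zeros over $\EC_-$. In suitable coordinates $(x,x')$ centred at $\gamma_0$, the map $\varphi$ is $x'$ plus a quadratic map. After rescaling, the quadratic map has coefficients in $\pi_KO\langle t\rangle$. We can then solve for $x'$ as a power series in $x$ over $O\langle t\rangle$. This gives a convergent parametrization $x\mapsto\gamma(x)$ of the zeros of $\varphi$, with $\gamma(0)=\gamma_0$, and with $\gamma(x)\in\Gamma_-$ for small $x\in K\langle t\rangle^s$. Here $s=\dim\Gamma''$.

The series $\mathrm{pr}(\gamma(x))$ has invertible linear part over $\EC_0$. Since $\EC_+$ is dense, we can choose a basis of $\Gamma''$ in which
\[\mathrm{pr}(\gamma(x))=p_0+x+\psi(x),\]
where $\psi(0)=0$ and $\psi$ is $|\pi_K|$-Lipschitz near $0$. Write $p_0=p_++\varepsilon$, with $p_+\in\EC_+^s$ and $\varepsilon$ very small. Let $\Pi:\EC_0\to K\langle t\rangle$ be the projection on the nonnegative powers of $t$. It has norm $1$ and its kernel lies in $\EC_+$. The contraction
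\[x\longmapsto-\Pi(\varepsilon+\psi(x))\]
has a small fixed point $x\in K\langle t\rangle^s$. For this $x$ we have $\mathrm{pr}(\gamma(x))\in\Gamma''$. Hence
\[\gamma(x)\in\Gamma_-\cap\Gamma_+=\Gamma\otimes_\Lambda K(t)\subset F^n.\]
The vector $v+\gamma(x)$ is isotropic. It is nonzero because the differential of $\varphi$ does not vanish at $\gamma(x)$. This completes the induction. It proves Theorem \ref{B}, and Theorem \ref{A} when $u_0(k)\ge2$.

\subsection{Residue fields without extensions of even degree}\label{odd}

It remains to prove Theorem \ref{A} when $u_0(k)=1$. Every finite extension of $k$ then has odd degree, so $u_d(k)=2^d$. We need $u_d(K)\le2^{d+1}$, and this follows from known results.

Suppose that $K$ has characteristic $0$. There is an algebraic extension $K'/K$, a union of extensions of odd degree, which is henselian and discretely valued with residue field $\overline k$. The field $K'$ is $C_1$ by Lang's theorem \cite{Lang}. So $u_d(K')\le2^{d+1}$, and isotropy descends along extensions of odd degree. Here we use that every finite extension of $K$ becomes, over each layer of odd degree, an algebra with a residue field of odd relative degree, and that these residue fields can be chosen compatibly. The same holds for function fields over $K$.

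Otherwise $K=k((X))$. A system of $s$ quadratic forms in more than $s$ variables over $k$ has a nontrivial zero over an extension of odd degree. This is Leep's property $\mathcal A_0(2)$. By \cite[Theorems 2.3 and 2.5]{Leep}, the property $\mathcal A_i(2)$ passes to finite extensions, and gives $\mathcal A_{i+1}(2)$ for rational function fields and Laurent series fields in one variable. So function fields in $d$ variables over $K$ satisfy $\mathcal A_{d+1}(2)$, and have $u$-invariant at most $2^{d+1}$. Theorem \ref{A} is proved. \qed

\section{Some comments on Laurent series fields}\label{comments}

When $u_0(k)\geq2$, Theorem \ref{B} and the order valuation give
\[2u(k(x_1,\dots,x_{m-1}))\le u(k((t_1,\dots,t_m)))\le2u_{m-1}(k),\]
and the right-hand side is the exact supremum over the finite extensions of $k((t_1,\dots,t_m))$. Hu's conjecture \cite[Conjecture 5.5]{Hu} concerns the Laurent series field itself, and predicts its $u$-invariant from rational function fields alone. The two inequalities give this whenever $u_{m-1}(k)$ is attained by $k(x_1,\dots,x_{m-1})$. We do not know whether this is always so, and we do not prove the conjecture in general. We have also not treated residue characteristic $2$, or the Elman--Lam $u$-invariant of real fields.

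\end{document}
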